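\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathptmx}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Ends for the half-Laplacian]{Rigidity of ends for the half-Laplacian Allen-Cahn equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical Allen-Cahn equation in the plane has entire solutions whose four ends meet at any prescribed angle. We prove that this freedom disappears when the Laplacian is replaced by its square root, although both equations have the length functional as their sharp interface limit. We obtain two results for every nonconstant solution with energy growth $O(R\log R)$. First, the energy is quantized. Second, the solution has a unique blow-down, and its interface consists of $N$ lines of multiplicity one meeting at equal angles. No stability, symmetry or asymptotic behavior is assumed. For bistable potentials the same conclusions hold for all nonconstant solutions of finite Morse index.
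\end{abstract}

\maketitle

\section{Introduction}

In this article we determine the behavior at infinity of entire solutions of
\begin{equation}\label{main}
(-\Delta)^{1/2}u+W'(u)=0,\quad |u|\le 1\quad \mbox{in}\quad \R^2,
\end{equation}
where $W$ is a double well potential, not necessarily even:
\begin{equation}\label{W1}
W\in C^3[-1,1],\quad W(\pm1)=W'(\pm1)=0<W''(\pm1),\quad W>0\ \mbox{ in }(-1,1).
\end{equation}
The standard examples are $(1-u^2)^2/4$ and the Peierls-Nabarro potential $1+\cos \pi u$. In terms of the bounded harmonic extension $U(x,y)$ of $u$, (\ref{main}) is the boundary reaction problem
\begin{equation}\label{ext}
\Delta U=0\quad\mbox{in}\quad \R^3_+,\qquad \partial_yU=W'(U)\quad\mbox{on}\quad \{y=0\},
\end{equation}
and the energy in the half ball of radius $r$ centered at $x\in\R^2$ is
$$E(x,r)=\frac12\int_{B_r^+(x)}|\nabla U|^2+\int_{B_r(x)}W(u).$$

For the classical equation $\Delta u=W'(u)$ in $\R^2$ the picture at infinity is well understood. Under linear energy growth the blow-down is a unique finite union of half lines (Wang \cite{wang}), and finite Morse index implies finitely many ends (Wang-Wei \cite{ww}). The directions of the ends are flexible. Del Pino-Kowalczyk-Pacard-Wei \cite{dkpw} constructed solutions with many nearly parallel ends, and Kowalczyk-Liu-Pacard \cite{klp} proved that every angle occurs for solutions with four ends.

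It is natural to ask which configurations of ends occur for (\ref{main}). Its sharp interface limit is again the length functional \cite{abs}. Cabr\'e-Sol\`a-Morales \cite{csm} proved that in one dimension there is an increasing solution from $-1$ to $1$, unique up to translation and called the layer, and that stable solutions in the plane are one dimensional. Cinti \cite{cinti} constructed saddle solutions when $W$ is even. These examples satisfy (see \cite{cc})
\begin{equation}\label{growth}
E(0,R)\le CR\log R,\qquad R\ge 2.
\end{equation}
For general critical points with this size of energy, Kumar \cite{kumar} proved concentration on a stationary rectifiable varifold. For a cone in the plane, stationarity only says that the weighted sum of the directions is zero. We show that much more is true.

Our first result is the quantization of energy.

\begin{thm}\label{thm-q}
Let $W$ satisfy (\ref{W1}) and let $u$ be a nonconstant solution of (\ref{main}) satisfying (\ref{growth}). Then there is an integer $N\ge1$ such that
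$$\lim_{R\to\infty}\frac{E(0,R)}{R\log R}=\frac{4N}{\pi}.$$
\end{thm}

One half line of the layer carries the energy $\frac2\pi R\log R$ to leading order, so $2N$ is the number of ends. Our main result says that these ends are distinct and evenly distributed.

\begin{thm}\label{thm-a}
Let $u$ and $N$ be as in Theorem \ref{thm-q}. There exist $\theta_0\in\R$ and $C>0$ such that for large $r$
$$\big|u(re^{i\theta})-\sgn\sin N(\theta-\theta_0)\big|\le \frac{C}{r\,|\sin N(\theta-\theta_0)|}$$
whenever $|\sin N(\theta-\theta_0)|\ge C(\log r)^{-1/18}$. In particular $u$ has a unique blow-down, whose interface consists of $N$ lines meeting at equal angles.
\end{thm}

As an application we consider solutions of finite Morse index. This means that the subspaces of $C^1_c(\overline{\R^3_+})$ on which $\int_{\R^3_+}|\nabla\Phi|^2+\int_{\R^2}W''(u)\Phi^2$ is negative definite have bounded dimension.

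\begin{thm}\label{thm-m}
In addition to (\ref{W1}), suppose that $W'$ has exactly one zero $b$ in $(-1,1)$ and that $W''(b)<0$. Then the conclusions of Theorems \ref{thm-q} and \ref{thm-a} hold for every nonconstant solution of (\ref{main}) with finite Morse index. Outside a compact set, $\{u=b\}$ consists of exactly $2N$ disjoint curves, and the asymptotic angle between consecutive curves is $\pi/N$.
\end{thm}

\begin{rem}
By Lemmas \ref{lem-far} and \ref{lem-en} below, (\ref{growth}) holds if $|u|$ is close to $1$ outside a bounded neighborhood of finitely many half lines. Hence the solutions of \cite{dkpw,klp} with unequal angles have no counterpart for (\ref{main}). For example, four ends always form a right-angled cross.
\end{rem}

\begin{rem}
To deduce Theorem \ref{thm-m} we show that finite Morse index implies (\ref{growth}). The estimate of Figalli-Serra \cite{fs} for stable solutions gives $R\log^2R$. Sharp energy bounds under finite Morse index are the subject of the recent preprint \cite{sharp}. We claim no priority for this implication and prove it only to keep the article self-contained. The new content of Theorem \ref{thm-m} is the description of the ends.
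\end{rem}

\begin{rem}
We do not classify the solutions with a given $N$, and we do not expect the exponent $1/18$ to be optimal.
\end{rem}

The idea of the proof is as follows. Let $t=\log r$. The force transmitted along an end at distance $r$ has size $\frac2\pi t$, while the other ends exert a transversal force of order one in each unit interval of $t$. So the direction of the end turns at a rate of order $1/t$. Since $\int dt/t=\infty$, the directions have to approach an equilibrium of alternating logarithmic charges on the circle, and the only such equilibrium is the regular polygon. The main difficulty is that one direction could hide several interfaces separated at intermediate scales. We exclude this by comparing one Pohozaev identity at the largest scale and at all intermediate scales.

Several ingredients have predecessors. The lower bound in Lemma \ref{lem-en} follows the $\eta$-ellipticity argument of Bethuel-Brezis-Orlandi \cite{bbo} (see \cite{kumar} for boundary reactions). Second moments of clusters were used for the Ginzburg-Landau heat flow by Bethuel-Orlandi-Smets \cite{bos}. The interaction energy of the ends is that of boundary vortices \cite{kurzke}. For singular Liouville equations, local Pohozaev identities place blowup points on a regular polygon \cite{kl,bt}, and Wei-Zhang \cite{wz} estimated the deviation from the polygon through a circulant matrix with entries $1/\sin^2$. We use an alternating version of that matrix to obtain the rate in Theorem \ref{thm-a}.

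The article is organized as follows. Section two contains basic estimates and the Pohozaev identities. Theorem \ref{thm-q} is proved in section three, Theorem \ref{thm-a} in section four and Theorem \ref{thm-m} in section five. Appendix A classifies the equilibria and Appendix B contains a residue computation.

\medskip
{\bf Notation:} $B_r(x)$ is a disk in $\R^2$ and $B_r^+(x)$ is the half ball over it. $S$ is the closed upper unit hemisphere, $\partial S$ is the unit circle of $\R^2$, and $D_\rho(q)$ is a geodesic disk in $S$. For a measure $\nu$ we write $\nu(\chi)=\int\chi\,d\nu$, and $|\nu|$ is its total mass. The positive constants $c,C$ may vary between lines. The solution $u$ is always nonconstant.

\section{Preliminary estimates}

By \cite{csm}, $U$ is bounded in $C^{2,\alpha}$ and $|\nabla U|\le C/(1+y)$. We fix $\beta\in(0,1)$ and $c_0>0$ such that $W''(s)\ge c_0$ for $\beta\le|s|\le1$, and we set
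$$Z=\{x\in\R^2:\ |u(x)|\le\beta\},\qquad d(X)=\dist(X,Z),\quad X\in\overline{\R^3_+}.$$

\begin{lem}\label{lem-far}
$Z$ is not empty and
$$1-|u|\le\frac{C}{1+d},\qquad |\nabla U|\le \frac C{1+d},\qquad |\nabla u|+W(u)\le\frac{C}{(1+d)^2}.$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-far}:}
Suppose, say, that $u>\beta$ in $B_{4r}(x_0)$, $r\ge1$. Both $w=1-U$ and $w=\partial_{x_i}U$ are harmonic and satisfy $\partial_yw=aw$ on this disk for some function $a\ge c_0$. For $x_1\in B_{3r}(x_0)$ the harmonic function
$$\bar w=r^{-2}(|x-x_1|^2-2y^2)+3r^{-1}(y+1/c_0)$$
is at least $1$ on the round part of $\partial B_r^+(x_1)$ and satisfies $\partial_y\bar w\le a\bar w$ on the flat part. By the maximum principle
$$|w(x_1,y)|\le Cr^{-1}(1+y)\sup_{B_r^+(x_1)}|w|,\qquad 0\le y\le r.$$
Thus $1-U\le C(1+y)/r$ in $B^+_{3r}(x_0)$. Interior estimates for $y\ge1$ and boundary Schauder estimates for $y\le 1$ give $|\nabla U|\le C/r$ in $B^+_{2r}(x_0)$. Then the choice $w=\partial_{x_i}U$ gives $|\nabla u(x_0)|\le C/r^2$. Together with $|\nabla U|\le C/(1+y)$ this proves the estimates. If $Z$ were empty, letting $r\to\infty$ would show that $u$ is constant. $\Box$

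\begin{rem}\label{rem-conv}
Suppose that $r_k\to\infty$ and that the sets $(Z-x_k)/r_k$ accumulate only on a finite union $\Sigma$ of half lines. Along a subsequence, $u(x_k+r_k\cdot)$ tends to $1$ or $-1$ in each component of $\R^2\setminus\Sigma$, and $U(x_k+r_k\cdot)$ tends smoothly in $\{y>0\}$ to the Poisson integral of the limit. On compact subsets of $\overline{\R^3_+}\setminus\Sigma$ the rescaled gradients are bounded and $r_kW\to0$, by Lemma \ref{lem-far}. So away from $\Sigma$ we may pass to the limit in all the quadratic integrals below.
\end{rem}

Let $\Theta(x,r)=E(x,r)/r$. Multiplying (\ref{ext}) by $(X-x)\cdot\nabla U$ gives the usual monotonicity formula
\begin{equation}\label{mono}
r\partial_r\Theta(x,r)=\int_{\partial B_r^+(x)\cap\{y>0\}}|\partial_rU|^2+\frac1r\int_{B_r(x)}W(u).
\end{equation}
In particular, after an integration by parts in $r$,
\begin{equation}\label{riesz}
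\int_{B_r(x)}\frac{W(u(x'))}{|x-x'|}dx'\le2\Theta(x,r).
\end{equation}

\begin{lem}\label{lem-en}
For $r\ge2$,
\begin{align}
E(x,r)&\le C\log r\int_{B_{8r}(x)}W(u)+Cr,\label{up-W}\\
\int_{B_r^+(x)}|\nabla U|^2&\le C\log r\int_{B_{8r}(x)}|\nabla u|+Cr,\label{up-BV}\\
\Theta(x,r)&\ge c\log r\qquad\mbox{if}\quad x\in Z.\label{low}
\end{align}
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-en}:}
All balls are centered at $x$. The truncation $\tilde u=\max(-1,\min(1,u/\beta))$ satisfies
$$|\nabla\tilde u|+|u-\tilde u|^2+|W'(u)|^2\le CW(u).$$
Let $v$ be $u$ or $\tilde u$, let $\rho\ge4r\ge 4$, and let $\bar v$ be the mean of $v$ on $B_{2\rho}$. Let $g$ be $v-\bar v$ multiplied by a cut-off function which is $1$ on $B_\rho$ and is supported in $B_{2\rho}$, and let $G$ be the harmonic extension of $g$. By the Poincar\'e inequality $\|\nabla g\|_1\le C\int_{B_{2\rho}}|\nabla v|$.

In $B_{2r}^+$ the function $U-\bar v-G$ differs from the Poisson integral of $(u-v)1_{B_\rho}$ by $O(r/\rho)$. We test (\ref{ext}) with $\phi^2(U-\bar v-G)$, where $\phi$ is a cut-off function between $B_r^+$ and $B_{2r}^+$, and obtain
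\begin{equation}\label{cacc}
\int_{B_r^+}|\nabla U|^2\le C\int_{\R^3_+}|\nabla G|^2+C\int_{B_\rho}\big(|W'(u)||u-v|+|u-v|^2\big)+C\frac{r^3}{\rho^2}.
\end{equation}
Since $|\nabla_xG|\le C\min(1,y^{-1},\rho^2y^{-3})$ and $\|\nabla_xG(\cdot,y)\|_1\le\|\nabla g\|_1$,
$$\int|\nabla G|^2=2\int|\nabla_xG|^2\le C\log\rho\,\|\nabla g\|_1.$$
With $\rho=4r$ we obtain (\ref{up-W}) and (\ref{up-BV}).

For (\ref{low}) we take $v=\tilde u$ and use (\ref{riesz}):
$$\int|\nabla G|^2=\frac1{2\pi}\iint\frac{\nabla g(x')\cdot\nabla g(x'')}{|x'-x''|}\le C(1+\Theta(6\rho))\int_{B_{2\rho}}W(u).$$
As $x\in Z$ and $u$ is Lipschitz, $\Theta(r)\ge\Theta(1)\ge c_1>0$. Let $\rho=\lambda r$ and $\Delta=\Theta(6\rho)-\Theta(r)$. By (\ref{mono}), $\int_{B_{2\rho}}W\le3\rho\Delta$, so (\ref{cacc}) gives
$$\Theta(r)\le C\lambda\Delta\,(1+\Theta(r)+\Delta)+C\lambda^{-2}.$$
We fix $\lambda$ so that the last term is at most $c_1/2$. Then $\Delta\ge c$, that is, $\Theta(6\lambda r)\ge\Theta(r)+c$ for all $r\ge1$. This proves (\ref{low}). $\Box$

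\medskip

Next we set $V(t,\omega)=U(e^t\omega)$ for $\omega\in S$. A dot denotes $\partial_t$, and $\nabla V$ is the gradient on $S$. Then
\begin{equation}\label{cyl}
\ddot V+\dot V+\Delta_SV=0\quad\mbox{in }S,\qquad \partial_{\bf n}V=-e^tW'(V)\quad\mbox{on }\partial S,
\end{equation}
where ${\bf n}$ is the outer normal. Let $Z_t=\{q\in\partial S: e^tq\in Z\}$. We use three measures on $S$:
\begin{gather*}
m_t=\tfrac12(|\nabla V|^2+\dot V^2)d\omega+e^tW(V)d\theta,\\
\nu_t=\dot V^2d\omega+e^tW(V)d\theta,\qquad h_t=m_t-\dot V^2d\omega,
\end{gather*}
where $d\theta$ is arc length on $\partial S$. In these variables (\ref{low}) gives
\begin{equation}\label{clear}
\frac1\rho\int_{t-\rho}^{t+\rho}m_{t'}(D_\rho(q))dt'\ge c\log(\rho e^t)\qquad\mbox{if}\quad q\in Z_t,\quad 4e^{-t}\le\rho\le\tfrac1{10}.
\end{equation}

For a smooth function $\chi$ and a smooth vector field $Y$ on $S$, with $Y=Y^\theta\partial_\theta$ on $\partial S$, we define
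\begin{gather*}
P_Y=\int_S\dot V\,Y\cdot\nabla V,\qquad \F_{\chi,Y}=h_t(\chi)-P_Y,\\
\B_Y(V)=\int_S\Big(\nabla Y(\nabla V,\nabla V)-\frac12\dv Y\,|\nabla V|^2\Big).
\end{gather*}
The last integrand vanishes where $Y$ is conformal. Multiplying (\ref{cyl}) by $\chi\dot V$ and by $Y\cdot\nabla V$ we get
\begin{gather}
\frac{d}{dt}h_t(\chi)=\nu_t(\chi)-P_{\nabla\chi},\label{pi-1}\\
\dot P_Y+P_Y=\B_Y(V)-\frac12\int_S\dv Y\,\dot V^2-\int_{\partial S}\partial_\theta Y^\theta e^tW.\nonumber
\end{gather}
Together they give the Pohozaev identity
\begin{equation}\label{pi-2}
\dot\F_{\chi,Y}=\int_S\big(\chi+\tfrac12\dv Y\big)\dot V^2+\int_{\partial S}(\chi+\partial_\theta Y^\theta)e^tW+P_{Y-\nabla\chi}-\B_Y(V).
\end{equation}
If $\partial_{\bf n}\chi=0$ we write $\F_\chi=\F_{\chi,\nabla\chi}$. By (\ref{pi-1}),
\begin{equation}\label{pi-3}
\F_\chi=\frac{d}{dt}h_t(\chi)+h_t(\chi)-\nu_t(\chi).
\end{equation}

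For $q\in\partial S$ let $\zeta_{q,\rho}$ be a standard radial cut-off function, equal to $1$ on $D_\rho(q)$ and supported in $D_{2\rho}(q)$. For $e\in\R^2$ the Hessian of $e\cdot\omega$ on $S$ is $-(e\cdot\omega)$ times the metric. Therefore, with $Y=\nabla\chi$, the contribution of $D_\rho(q)$ to the right hand side of (\ref{pi-2}) is
\begin{equation}\label{core}
\left\{\begin{array}{ll}
0&\mbox{if}\quad \chi=(e\cdot\omega)\zeta_{q,\rho},\\
\nu_t(D_\rho(q))&\mbox{if}\quad\chi=\chi_{q,\rho}:=(1-q\cdot\omega)\zeta_{q,\rho}.
\end{array}\right.
\end{equation}

Finally let $H(t)=h_t(1)$. By (\ref{pi-1}) and (\ref{mono}),
\begin{equation}\label{H}
\dot H=|\nu_t|,\qquad H(t)=\Theta(0,e^t)+e^{-t}\int_{B_{e^t}}W(u).
\end{equation}
By (\ref{low}), $H(t)\ge ct$ for large $t$. In sections three and four we assume (\ref{growth}), so that for $t\ge1$
\begin{equation}\label{H-up}
H(t)\le Ct,\qquad |m_t|\le Ct+|\nu_t|,\qquad |\F_{\chi,Y}-m_t(\chi)|\le C_{\chi,Y}\big(|\nu_t|+\sqrt{t|\nu_t|}\big).
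\end{equation}

\section{Quantization of energy}

We first study a single hemisphere. For $\Lambda\ge10$ we say that $s$ is \emph{$\Lambda$-good} if
$$\int_{s-\ell}^{s+\ell}|\nu_t|dt\le2\Lambda\ell\qquad\mbox{for all}\quad 0<\ell\le1/\Lambda.$$
In particular $|\nu_s|\le\Lambda$. If $\int_t^{t+1}|\nu|\le A$, the maximal function inequality shows that all points of $[t+1/\Lambda,t+1-1/\Lambda]$ are $\Lambda$-good except for a set of measure at most $CA/\Lambda$. In the next two lemmas constants may depend on $\Lambda$.

\begin{lem}\label{lem-cen}
Let $s$ be large and $\Lambda$-good. There are at most $C$ points $q^j\in\partial S$, called centers, each belonging to some $Z_t$ with $|t-s|\le Ce^{-s}$, with the following properties. Let $\delta(\omega)$ be the distance from $\omega$ to the set of centers.

(a) If $K\ge2$, $|t-s|\le1/(100\Lambda)$ and $q\in Z_t$, then $\delta(q)\le6|t-s|/K+C_Ke^{-s}$.

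(b) $m_s(D_{e^{-s/2}}(q^j))\ge cs$.

(c) $|\nabla V|\le C/(e^{-s}+\delta)$ at $t=s$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-cen}:}
Let $q\in Z_t$, $|t-s|\le K\rho\le1/(100\Lambda)$ and $r=\rho e^s$. We claim that for some $r_K$
\begin{equation}\label{transport}
m_s(D_{2\rho}(q))\ge c\log r\qquad\mbox{if}\quad r\ge r_K.
\end{equation}
Let $I=[s-2K\rho,s+2K\rho]$. The set $I\times D_{2\rho}(q)$ corresponds to a subset of $B^+_{4Kr}(e^sq)$. Since $s$ is good, the integral of $W(u)$ over $B_{32Kr}(e^sq)$ is at most $CKr$. So (\ref{up-W}) gives $\int_Im_{t'}(D_{2\rho}(q))dt'\le C_K\rho\log r$. By (\ref{pi-1}) and the Cauchy-Schwarz inequality, the oscillation of $h_{t'}(\zeta_{q,\rho})$ on $I$ is at most $C_K\sqrt{\log r}$. By (\ref{clear}) its mean over $[t-\rho,t+\rho]$ is at least $c\log r-C_K$. This proves (\ref{transport}).

If $Z_{t'}\cap D_{3\rho}(q)=\emptyset$ for all $|t'-s|\le\rho$, then $m_s(D_{2\rho}(q))\le C$ by Lemma \ref{lem-far}. We increase $r_K$ and take $\rho=|t-s|/K$. It follows that, as long as $|t-s|\ge Kr_Ke^{-s}$, there is $q'\in Z_{t'}$ with
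$$|t'-s|\le|t-s|/K,\qquad \dist(q,q')\le3|t-s|/K.$$
We repeat this step until $|t'-s|<Kr_Ke^{-s}$, and then repeat it with $K=2$ until $|t'-s|<2r_2e^{-s}$. The total displacement of $q$ is at most $6|t-s|/K+C_Ke^{-s}$.

Every point of $Z$ is the center of a unit disk on which $\int W\ge c$. Since $s$ is good, a maximal $2$-separated subset of $Z\cap\{|\log|x|-s|<2r_2e^{-s}\}$ has at most $C$ elements. We take their directions as the centers. This proves (a). Part (b) is (\ref{transport}), and (c) follows from (a) with $K=2$ and Lemma \ref{lem-far}. $\Box$

\medskip

Let $s_k\to\infty$ be $\Lambda$-good. Along a subsequence the number of centers is fixed, each $q_k^j$ converges, and the limits $\alpha_{ij}=-\lim s_k^{-1}\log|q_k^i-q_k^j|\in[0,\infty]$ exist. For $\alpha\in(0,1)\setminus\{\alpha_{ij}\}$ let $\rho_k=e^{-\alpha s_k}$. An \emph{$\alpha$-cluster} is an equivalence class of centers for the relation $\alpha_{ij}>\alpha$. The cluster of $q_k^j$ is \emph{charged} if $V(s_k,\cdot)$ has opposite signs at the two ends of the arc $\partial S\cap D_{\rho_k}(q_k^j)$. By (a), along a further subsequence this property does not depend on large $k$, and it does not change when $\alpha$ varies between consecutive $\alpha_{ij}$.

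Let $\kappa_p(\alpha)$ be the number of charged $\alpha$-clusters that converge to $p$, and let $\kappa=\sum_p\kappa_p$. We also use the weighted means
$$A_s(L)=\frac{3}{2L}\int_{-L}^L\Big(1-\frac{|\sigma|}L\Big)^2|\nu_{s+\sigma}|d\sigma.$$

\begin{lem}\label{lem-slice}
In this situation
\begin{equation}\label{slice-1}
\frac{m_{s_k}}{s_k}\rightharpoonup\frac2\pi\sum_p\Big(\int_0^1\kappa_p(\alpha)d\alpha\Big)\delta_p,
\end{equation}
and for every $K\ge2$
\begin{equation}\label{slice-2}
\frac2\pi\kappa(\alpha)\le\liminf_{k\to\infty}A_{s_k}(Ke^{-\alpha s_k})+\frac{C}{K^2}.
\end{equation}
If $\kappa_p=1$ almost everywhere, the centers that converge to $p$ are within distance $e^{-s_k/3}$ of each other for large $k$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-slice}:}
We rescale $U$ around $e^{s_k}q_k^j$ at the length $\rho_ke^{s_k}$. Since $K$ is arbitrary in Lemma \ref{lem-cen}(a), the rescaled sets $Z$ accumulate only on the radial line. By Remark \ref{rem-conv} the limit is constant if the cluster is not charged. If it is charged, the limit is $\pm\frac2\pi\arctan(\xi/y)$, where $\xi$ is the signed distance to the line. Hence
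$$\rho_k\int_{\partial D_{\rho_k}(q_k^j)\setminus \partial S}\tfrac12|\nabla V(s_k)|^2$$
tends to $2/\pi$ for a charged cluster and to $0$ otherwise. The same holds on the corresponding part of $\{\delta=\rho_k\}$. By (c) these quantities are bounded, and $\{\delta\le e^{-s_k}\}$ carries bounded energy. Also $|\nu_{s_k}|\le\Lambda$. Now (\ref{slice-1}) follows from the coarea formula for $\delta$, the substitution $\delta=e^{-\alpha s_k}$ and dominated convergence.

By the same computation and (b), each disk $D_{e^{-s_k/2}}(q_k^j)$ contains a charged $\alpha$-cluster for some $\alpha>1/2$, and then for all larger $\alpha$. So if two centers converging to $p$ have $\alpha_{ij}\le1/3$, then $\kappa_p\ge2$ near $\alpha=1$. This proves the last assertion.

To prove (\ref{slice-2}) we choose one center $q$ in each $\alpha$-cluster and let $\chi=\sum_q\chi_{q,\rho_k}$, $L=K\rho_k$. By (\ref{pi-2}), (\ref{core}), the convergence above and Appendix B,
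\begin{equation}\label{vir}
\dot\F_\chi(t)\le|\nu_t|-\frac2\pi\kappa(\alpha)+o(1)\qquad\mbox{uniformly for}\quad |t-s_k|\le L.
\end{equation}
On the other hand $0\le\chi\le C\rho_k^2$. So (\ref{pi-3}), (\ref{H-up}) and two integrations by parts give
$$\int_{-L}^L\Big(1-\frac{|\sigma|}L\Big)^2\dot\F_\chi(s_k+\sigma)d\sigma
=\frac2{L^2}\int_{-L}^Lh_{s_k+\sigma}(\chi)d\sigma-\frac4Lh_{s_k}(\chi)+O(\rho_k^2s_k).$$
Here $h_t(\chi)\ge-C\rho_k^2|\nu_t|$. Moreover $h_{s_k}(\chi)\le C\rho_k^2$ by (c), because each cluster has diameter $o(\rho_k/s_k)$. Thus the weighted mean of $\dot\F_\chi$ is at least $-CK^{-2}-o(1)$. Comparing with (\ref{vir}) we obtain (\ref{slice-2}). $\Box$

\medskip

We call a sequence $T_k\to\infty$ \emph{regular} if $H(t_k)-H(T_k)=o(T_k)$ whenever $t_k/T_k\to1$.

\begin{prop}\label{prop-one}
Let $T_k$ be regular. Along a subsequence there are distinct points $p_1,\dots,p_J\in\partial S$, with $J\ge2$ even, such that the following holds whenever $t_k/T_k\to1$.

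(i) The sets $Z_{t_k}$ accumulate only at the $p_i$, and $V(t_k,\cdot)\to V_*$, where $V_*$ is a fixed harmonic function on $S$ whose boundary values are $\pm1$ and change sign at every $p_i$.

(ii) $t_k^{-1}\int_{t_k}^{t_k+1}m_t\,dt\rightharpoonup\frac2\pi\sum_i\delta_{p_i}$. In particular $H(T_k)/T_k\to2J/\pi$.

(iii) If the $t_k$ are $\Lambda$-good, the centers near each $p_i$ are within distance $e^{-t_k/3}$ of each other for large $k$.
\end{prop}

\noindent{\bf Proof of Proposition \ref{prop-one}:}

\emph{Step one: the limit does not depend on $t_k$.} Along a subsequence,
$$T_k^{-1}\int_{T_k}^{T_k+1}m_t\,dt\rightharpoonup\mu\ne0.$$
All limits of this kind are supported on $\partial S$, since $|\nabla U|\le C/y$. Let $\theta+i\eta$ be the conformal (Mercator) coordinate on $S$, with $\eta=0$ on $\partial S$. Given a smooth function $\varphi(\theta)$, we choose $\chi$ and $Y$ so that near $\partial S$
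$$\chi=\varphi,\qquad Y=\big(\varphi'-\tfrac12\eta^2\varphi'''\big)\partial_\theta+\eta\varphi''\partial_\eta.$$
The trace free symmetric part of $\nabla Y$ is $O(\eta^2)$ and $Y-\nabla\chi=O(\eta)$. As $|\nabla V|+|\dot V|\le C/\eta$ near $\partial S$, (\ref{pi-2}) gives $|\dot\F_{\chi,Y}|\le C(1+|\nu_t|)$. By regularity $\F_{\chi,Y}(t_k)=\F_{\chi,Y}(T_k)+o(T_k)$. So by (\ref{H-up}), for every fixed interval $I$,
\begin{equation}\label{same}
\frac1{|I|t_k}\int_{t_k+I}m_t\,dt\rightharpoonup\mu,\qquad\mbox{and}\quad \frac{m_{t_k}}{t_k}\rightharpoonup\mu\quad\mbox{if }|\nu_{t_k}|\mbox{ is bounded}.
\end{equation}

By (\ref{clear}) and (\ref{same}), every accumulation point of $Z_{t_k}$ is an atom of $\mu$ of mass at least $c$. Let $p_1,\dots,p_J$ be the atoms of mass at least $c$. By Lemma \ref{lem-far}, $\mu=\sum\mu_i\delta_{p_i}$. For $q\notin\{p_i\}$ and large $k$, $V(t,q)$ does not change sign between $T_k$ and $t_k$. So along a subsequence $V(t_k,\cdot)$ tends to a harmonic function $V_*$ that does not depend on $t_k$. Its boundary values are $\pm1$, and they jump by $2d_i$ at $p_i$ with $d_i\in\{0,\pm1\}$. We set $A=\frac2\pi\sum d_i^2$.

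\emph{Step two: the largest scale.} Let $\chi=\sum\chi_{p_i,\rho}$ with $\rho$ small and fixed. By (\ref{pi-2}), (\ref{core}), Remark \ref{rem-conv} and Appendix B,
\begin{equation}\label{top}
\dot\F_\chi(t_k)=|\nu_{t_k}|-A+o(1)\qquad\mbox{whenever}\quad t_k/T_k\to1.
\end{equation}
Since $\mu(\chi)=0$, there is $t_k''\in[T_k,T_k+1]$ with $\F_\chi(t_k'')\le\epsilon_kT_k$, where $\epsilon_k\to0$. We choose $\gamma_k\to0$ with $\epsilon_k/\gamma_k\to0$ and $\gamma_k^2T_k\to\infty$. Then we choose $t_k'\in[(1-2\gamma_k)T_k,(1-\gamma_k)T_k]$ with $|\nu_{t_k'}|\le C/\gamma_k$. Since $|\nabla\chi|^2\le C\chi$, we have $\F_\chi\ge-C|\nu_t|$. Therefore $\F_\chi(t''_k)-\F_\chi(t'_k)\le o(t_k''-t_k')$. Integrating (\ref{top}) we find $t_k$ with $t_k/T_k\to1$ and
\begin{equation}\label{unit}
\int_{t_k}^{t_k+1}|\nu_t|dt\le A+o(1).
\end{equation}

\emph{Step three: the intermediate scales.} Let $\bar A(s)=\int_0^1A_s(e^{-\alpha t_k}/\Lambda)d\alpha$. By (\ref{unit}) and Fubini's theorem, the integral of $\bar A$ over $[t_k+1/\Lambda,t_k+1-1/\Lambda]$ is at most $A+o(1)$. Given $\epsilon>0$, we can therefore fix a large $\Lambda$ and find $\Lambda$-good $s_k\in[t_k,t_k+1]$ with $\bar A(s_k)\le A+\epsilon$.

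We integrate (\ref{slice-2}) over a compact subinterval of $(0,1)$. After a change of variable, the integral of $A_{s_k}(Ke^{-\alpha s_k})$ is at most $\bar A(s_k)$ for large $k$. Fatou's lemma and $K\to\infty$ give $\frac2\pi\int_0^1\kappa\le A+\epsilon$. By (\ref{slice-1}) and (\ref{same}) this means $\sum\mu_i\le A+\epsilon$.

If $d_i\neq0$, some $\alpha$-cluster near $p_i$ is charged. So $\kappa_{p_i}\ge d_i^2$ and $\mu_i\ge\frac2\pi d_i^2$. As $\epsilon$ is arbitrary, $\mu_i=\frac2\pi d_i^2$ for every $i$. Since $\mu_i>0$ we obtain $|d_i|=1$, and $J$ is even. This proves (i) and (ii). For any good sequence, (\ref{slice-1}) and (\ref{same}) now force $\kappa_{p_i}=1$ almost everywhere, and (iii) follows from Lemma \ref{lem-slice}. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{thm-q}:}
Suppose that $H(t)/t$ does not converge. Then there are an interval $[a,a']\subset(0,\infty)\setminus\frac2\pi\mathbb N$ and times $T_k<T_k'$ tending to infinity such that $H/t$ stays in $[a,a']$ on $[T_k,T_k']$, equals $a'$ at $T_k$ and equals $a$ at $T_k'$. Since $H$ is increasing, $T_k'\ge(a'/a)T_k$. Along a subsequence the monotone functions $\tau\mapsto H(\tau T_k)/T_k$ converge. If $\tau\in(1,a'/a)$ is a continuity point of the limit, then $\tau T_k$ is regular. This contradicts Proposition \ref{prop-one}(ii).

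Hence $H(t)/t$ converges, every sequence is regular, and $J=2N$ is the same for all sequences. Finally, by (\ref{H}),
$$0\le H(t)-\Theta(0,e^t)\le\int_{-\infty}^te^{s-t}\dot H(s)ds=\int_{-\infty}^te^{s-t}(H(t)-H(s))ds=o(t).$$
The theorem follows. $\Box$

\section{Location of the ends}

For large integers $n$ let $I_n=[(n-5)^2,(n+5)^2]$. Proposition \ref{prop-one} applies to every subsequence of $T_n=n^2$, and it always produces $2N$ distinct points. So there are $\rho>0$ and cyclically ordered points $\bar p^n_1,\dots,\bar p^n_{2N}\in\partial S$, at mutual distances at least $10\rho$, for which (i) and (ii) of that proposition hold up to $o(1)$, uniformly for $t\in I_n$. We label the points so that $\bar p_i^{n+1}-\bar p_i^n\to0$.

Let $\zeta_i=\zeta_{\bar p_i^n,\rho}$. The force $F_i^n(t)\in\R^2$ along the $i$-th end is defined by
$$F_i^n(t)\cdot e=\F_{(e\cdot\omega)\zeta_i}(t),\qquad t\in I_n,\quad e\in\R^2.$$
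By (\ref{core}) and Lemma \ref{lem-far}, $|\dot F_i^n|\le C$, and $F_i^{n+1}-F_i^n=O(1)$ on $I_n\cap I_{n+1}$. Averaging over unit intervals and using (\ref{H-up}) we obtain
\begin{equation}\label{force}
F_i^n(t)=\frac2\pi t\,(\bar p_i^n+o(1)).
\end{equation}

For $n^2\le t<(n+1)^2$ we set $\E(t)=H(t)-\sum_i|F_i^n(t)|$. Then $\E(t)=o(t)$ and
\begin{equation}\label{E-inc}
\E(t')-\E(t)\ge\int_t^{t'}|\nu|-C_0(1+t'-t),\qquad t'\ge t.
\end{equation}
If $q_i\in\partial S$ and $\chi=\sum_i(1-q_i\cdot\omega)\zeta_i$, then by linearity and Lemma \ref{lem-far}
\begin{equation}\label{F-E}
\F_\chi=\E+\sum_i\big(|F_i^n|-F_i^n\cdot q_i\big)+O(1)\qquad\mbox{on}\quad I_n.
\end{equation}

\begin{lem}\label{lem-E}
$\E(t)\le C$ for all large $t$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-E}:}
Let $A=2C_0+1$, and suppose first that $\int_t^{t+1}|\nu|\le A$. We choose $s'\in[t,t+\frac14]$ with $|\nu_{s'}|\le4A$, and a $\Lambda$-good $s\in[t+\frac12,t+\frac34]$, where $\Lambda$ depends only on $A$. Let $q_i$ be a center at time $s$ near $\bar p_i^n$, and let $\chi$ be as in (\ref{F-E}). By Proposition \ref{prop-one}(iii) and Lemma \ref{lem-cen}(c), $h_s(\chi)\le C$. Also $h_{s'}(\chi)\ge-C$. We write (\ref{pi-3}) as
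\begin{equation}\label{exp}
\frac d{dt}\big(e^th_t(\chi)\big)=e^t\big(\F_\chi+\nu_t(\chi)\big).
\end{equation}
It follows that $\F_\chi\le C$ somewhere in $[s',s]$. By (\ref{F-E}) and (\ref{E-inc}), $\E(t)\le C_1$ for a fixed constant $C_1$.

Consequently, if $t$ is large and $\E(t)>C_1$, then $\int_t^{t+1}|\nu|>A$, and (\ref{E-inc}) gives $\E(t+1)\ge\E(t)+1$. Iterating this contradicts $\E(t)=o(t)$. $\Box$

\medskip

Now we define the directions of the ends by $p_i^n=F_i^n(n^2)/|F_i^n(n^2)|$.

\begin{lem}\label{lem-width}
For $(n-1)^2\le t\le(n+2)^2$, every point of $Z_t$ is within distance $Cn^{-1/3}$ of some $p_i^n$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-width}:}
We take $q_i=p_i^n$ in (\ref{F-E}). On $I_n$ the direction of $F_i^n$ changes by $O(1/n)$ and $|F_i^n|\le Cn^2$, so $\F_\chi=\E+O(1)$.

Let $\psi$ be a cut-off function supported in $[(n-5)^2,(n-4)^2]$ and equal to $1$ there except on two unit intervals. By (\ref{pi-3}), (\ref{H-up}) and $h_t(\chi)\ge-C|\nu_t|$, we have $\int\psi\F_\chi\ge-Cn^2$. So $\E\ge-Cn$ at some point of this interval. Now (\ref{E-inc}) and Lemma \ref{lem-E} give
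$$\int_{(n-4)^2}^{(n+5)^2}|\nu_t|dt\le Cn.$$
We integrate (\ref{exp}) from a time in $[(n-4)^2,(n-3)^2]$ at which $|m_t|\le Cn^2$, and we use $\F_\chi\le C$. This gives $h_t(\chi)\le Cn$ on $[(n-2)^2,(n+5)^2]$. Thus $\int_{t-1}^{t+1}m_{t'}(\chi)dt'\le Cn$ for $t$ as in the statement.

Let $q\in Z_t$ have distance $2a\ge2/n$ from $\{p_i^n\}$. We already know that $a=o(1)$, so $\chi\ge ca^2$ on $D_a(q)$. Then (\ref{clear}) gives $a^3n^2\le Cn$. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{thm-a}:}
Let $\theta_1^n<\dots<\theta_{2N}^n<\theta_1^n+2\pi$ be arguments of the $p_i^n$, chosen so that $\theta_i^{n+1}-\theta_i^n\to0$. We define
$$f_i(\theta)=\sum_{j\ne i}(-1)^{i-j+1}\cot\frac{\theta_i-\theta_j}2,\qquad
\mathcal W(\theta)=2\sum_{i<j}(-1)^{i-j+1}\log\sin\frac{\theta_j-\theta_i}2,$$
so that $f=\nabla\mathcal W$.

Let $V_*^n$ be the harmonic function on $S$ whose boundary values are $\pm1$, change sign at the $p_i^n$, and have the sign of $V$ away from these points. By Lemmas \ref{lem-width} and \ref{lem-far}, $\|V(t)-V^n_*\|_{L^1(\partial S)}\le Cn^{-1/3}$ for $(n-1)^2\le t\le(n+2)^2$. Differentiating the Poisson integral we get, for $n^2\le t\le(n+1)^2$,
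$$|\nabla(V-V_*^n)|+|\dot V|\le\frac{C}{\omega_3^3}\int e^{-|t'-t|}\|V(t')-V_*^n\|_{L^1(\partial S)}dt'\le\frac{Cn^{-1/3}}{\omega_3^3}.$$
On $D_{2\rho}(\bar p_i^n)\setminus D_\rho(\bar p_i^n)$ the left hand side is also bounded, so its integral there is $O(n^{-1/9})$. By (\ref{pi-2}), (\ref{core}) and Appendix B,
$$\dot F_i^n=\frac2\pi\Big(p_i^n+f_i(\theta^n)(p_i^n)^\perp\Big)+O(n^{-1/9}),$$
where $\perp$ is the rotation by $\pi/2$. After integration,
$$F_i^{n+1}((n+1)^2)-F_i^n(n^2)=\frac{4n}\pi\Big(p_i^n+f_i(\theta^n)(p_i^n)^\perp\Big)+O(n^{8/9}).$$
The radial component gives $|F_i^n(n^2)|=\frac2\pi n^2+O(n^{17/9})$. Then the angular component gives
\begin{equation}\label{flow}
\theta^{n+1}-\theta^n=\frac2nf(\theta^n)+O(n^{-10/9}).
\end{equation}

The points $p_i^n$ are uniformly separated, so $\mathcal W$ and its derivatives are bounded near the $\theta^n$. By (\ref{flow}),
$$\mathcal W(\theta^{n+1})-\mathcal W(\theta^n)=\frac2n|f(\theta^n)|^2+O(n^{-10/9}).$$
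Hence $\sum|f(\theta^n)|^2/n<\infty$. As $f(\theta^{n+1})-f(\theta^n)=O(1/n)$, it follows that $f(\theta^n)\to0$. By Lemma \ref{lem-poly} all the gaps between consecutive angles tend to $\pi/N$. Since $\sum_if_i=0$, (\ref{flow}) also shows that $\sum_i\theta_i^n$ converges, with error $O(n^{-1/9})$. So $\theta^n$ converges to a regular polygon $\theta^*$.

Let $\xi^n$ be the component of $\theta^n-\theta^*$ orthogonal to $(1,\dots,1)$. By the rotation invariance of $f$, Lemma \ref{lem-circ} and (\ref{flow}), for large $n$
$$|\xi^{n+1}|\le(1-1/n)|\xi^n|+Cn^{-10/9}.$$
Therefore $|\theta^n-\theta^*|\le Cn^{-1/9}$. By Lemma \ref{lem-width}, $Z_t$ is within distance $Ct^{-1/18}$ of the vertices of $\theta^*$. The sign of $u$ alternates between the remaining sectors, and Lemma \ref{lem-far} gives the stated estimate. $\Box$

\section{Solutions with finite Morse index}

In this section $u$ and $W$ are as in Theorem \ref{thm-m}, and (\ref{growth}) is not assumed. In double integrals a prime denotes evaluation at $x'$. For a compactly supported Lipschitz function $\phi$ with harmonic extension $\Phi$, let
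$$Q(\phi)=\int_{\R^3_+}|\nabla\Phi|^2+\int W''(u)\phi^2=\frac1{4\pi}\iint\frac{(\phi-\phi')^2}{|x-x'|^3}+\int W''(u)\phi^2.$$
Since the index is finite, the second variation is nonnegative on functions supported outside some half ball $B_{R_0}^+$. Suppose that $\phi$ is supported in $\{|x|\ge R\}$ with $R\ge4R_0$. Then $|\Phi|+|\nabla\Phi|\le C\|\phi\|_\infty/R$ in $B^+_{2R_0}$. If $\xi$ is a cut-off function between $B^+_{R_0}$ and $B^+_{2R_0}$, then $\xi\Phi$ has zero trace, so $\int|\nabla(\Phi-\xi\Phi)|^2=\int|\nabla\Phi|^2+\int|\nabla(\xi\Phi)|^2$. Thus
\begin{equation}\label{stab}
Q(\phi)\ge-C\|\phi\|_\infty^2R^{-2}.
\end{equation}

We measure the oscillation of the direction of $\nabla u$ by
$$\Xi=|\nabla u||\nabla u'|-\nabla u\cdot\nabla u',\qquad \cS(B)=\iint_{B\times B}\frac{\Xi}{|x-x'|^3}.$$
For a disk $B$ of radius $\rho$, since $|u|\le 1$,
\begin{equation}\label{bv}
\Big(\int_B|\nabla u|\Big)^2=\Big|\int_B\nabla u\Big|^2+\iint_{B\times B}\Xi\le16\rho^2+8\rho^3\cS(B).
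\end{equation}
The next lemma is a variant of the $BV$ estimates in \cite{csv,fs}.

\begin{lem}\label{lem-S}
For large $|x|$ and $r=|x|/100$,
$$\int_{B_r(x)}|\nabla u|\le Cr(\log r)^{1/2},\qquad \cS(B_{2r}(x))\le Cr^{-1}(\log r)^{3/2}.$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-S}:}
Let $\eta$ be a cut-off function between $B_{2r}^+(x)$ and $B_{4r}^+(x)$. Expanding the squares,
$$Q(\eta|\nabla u|)=\sum_{i=1}^2Q(\eta u_{x_i})-\frac1{2\pi}\iint\frac{\eta\eta'\,\Xi}{|x-x'|^3}.$$
Using $\eta U_{x_i}$ as an extension, together with the linearized equation, we get $Q(\eta u_{x_i})\le\int|\nabla\eta|^2U_{x_i}^2$. Let $M(x)=r^{-1}\int_{B_r(x)}|\nabla u|$. Then (\ref{stab}) and (\ref{up-BV}) give
\begin{equation}\label{S-M}
r\cS(B_{2r}(x))\le C+C\log r\sup_{|x'-x|\le|x|/2}M(x').
\end{equation}
Next we cover $B_r(x)$ by disks of radius $\rho\le r/2$ with bounded overlap. By (\ref{bv}) and the Cauchy-Schwarz inequality, $M^2\le Cr^2/\rho^2+C\rho\,\cS(B_{2r})$. If $M$ is large we take $\rho=C'r/M$ with $C'$ large. In all cases $M^3\le C+Cr\cS(B_{2r})$.

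Hence the numbers $a_j=1+j^{-1/2}\sup\{M(x):2^j\le|x|<2^{j+1}\}$ satisfy $a_j^3\le C\max(a_{j-1},a_j,a_{j+1})$ for $j\ge j_0$. Also $a_j\le C2^j$. Iterating $j-j_0$ times gives $\log a_j\le C+Cj3^{j_0-j}$. So $a_j$ is bounded, and the lemma follows from (\ref{S-M}). $\Box$

\medskip

Let $\Gamma=\{u=b\}$. If $x_k\in Z$ and $|x_k|\to\infty$, any limit of $u(x_k+\cdot)$ is stable by (\ref{stab}), and it has $\Xi\equiv0$ by Lemma \ref{lem-S}. So it is a monotone function of one variable. The constant $b$ is unstable, so this function is not constant and its limits at infinity are $\pm1$. It is therefore the layer.

Consequently, far from the origin, $\Gamma$ is a $C^2$ curve, $u$ is close to a layer near each of its points, and $Z$ is within bounded distance of $\Gamma$. We integrate $|\nabla u|$ over long normal segments of $\Gamma$ and use (\ref{bv}). This gives
\begin{equation}\label{length}
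\mathcal H^1(\Gamma\cap B_\rho(x))^2\le(4+o(1))\rho^2+C\rho^3\cS(B_{2\rho}(x))
\end{equation}
for $\rho\le|x|/100$, where $o(1)\to0$ as $\rho\to\infty$. We write $r^*(x)=|x|/\log^2|x|$, and $\tau$ denotes a unit tangent of $\Gamma$.

\begin{lem}\label{lem-flat}
Let $x_k\in\Gamma$, $|x_k|\to\infty$, $\tau(x_k)\to\tau$, $r_k\to\infty$ and $r_k\le r^*(x_k)$. Then in any fixed disk, $(\Gamma-x_k)/r_k$ is eventually contained in a single arc, whose arc length parametrization converges to that of the line $\R\tau$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-flat}:}
At these scales the last term of (\ref{length}) is $o(\rho^2)$. A closed curve of diameter $\rho$ has length at least $2\rho$ and lies in a disk of radius $\rho/\sqrt3$. So there are no closed components at these scales. Hence both half arcs starting at $x_k$ leave $B_{Lr_k}(x_k)$, for any fixed $L$. By (\ref{length}) they converge, after scaling, to two radii, and no other part of $\Gamma$ meets $B_{Lr_k/2}(x_k)$.

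Let $v_\rho=\int_{B_\rho(x_k)}\nabla u$. By the identity in (\ref{bv}), $|v_{r_k}|\ge(4-o(1))r_k$. The rescaled $u$ tends to $1$ and $-1$ on the two sectors. So by the divergence theorem the radii are opposite and $v_{r_k}$ is asymptotically normal to them.

This applies to any sequence of radii. Hence $|v_\rho|\ge3\rho$ for $K\le\rho\le r_k$, if $K$ and $k$ are large. For $\rho\le\rho'\le2\rho$ in this range we have $|v_\rho||v_{\rho'}|-v_\rho\cdot v_{\rho'}\le C\rho^3\cS(B_{2\rho})$. So the directions of $v_\rho$ and $v_{\rho'}$ differ by at most $C(\rho\,\cS(B_{2r_k}))^{1/2}$. The sum of these bounds over dyadic $\rho$ is $o(1)$. Since $v_K$ is asymptotically normal to $\tau$, the lemma follows. $\Box$

\begin{lem}\label{lem-comp}
All components of $\Gamma$ meet a fixed disk.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-comp}:}
Suppose that a component $\Gamma_0$ has a large distance $R$ from the origin. It is a closed curve or a properly embedded line. Let $\Omega$ be the side of $\Gamma_0$ that does not contain the origin. We may assume that $u>b$ just outside $\Omega$, the other case being symmetric. Set $v=1-u\ge0$ and $\ell(x)=|x|^{9/10}$.

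Let $\zeta$ be $1$ where $\dist(x,\Omega)\le\ell$ and $0$ where $\dist(x,\Omega)\ge2\ell$, with $|\nabla^j\zeta|\le C\ell^{-j}$. On $\mathcal T=\{\ell/2\le\dist(x,\Omega)\le3\ell\}$, Lemmas \ref{lem-flat} and \ref{lem-far} give $v\le C/\ell$ and $|\nabla v|\le C/\ell^2$.

For compactly supported $\xi$ the linearized equation gives
$$\sum_iQ(\xi u_{x_i})=\frac1{4\pi}\iint(\xi-\xi')^2\frac{\nabla v\cdot\nabla v'}{|x-x'|^3}.$$
We take $\xi=\eta_L\zeta$, where $\eta_L$ is a cut-off function between $B_L$ and $B_{2L}$. By Lemma \ref{lem-S} and (\ref{bv}), $\int_{B_\rho(x)}|\nabla u|\le C\rho\log|x|$ for large $|x|$ and $\rho\le|x|/50$. It follows that $\min(1,|x-x'|^2/\ell^2)|\nabla u||\nabla u'||x-x'|^{-3}$ is integrable on $\{|x|\ge\max(|x'|,R/2)\}$. So we may let $L\to\infty$ in (\ref{stab}):
\begin{equation}\label{I-low}
I:=\iint(\zeta-\zeta')^2\frac{\nabla v\cdot\nabla v'}{|x-x'|^3}\ge-CR^{-2}.
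\end{equation}

Let $\psi(x,x')$ be a smooth cut-off function which is $0$ for $|x-x'|\le\epsilon(\ell+\ell')$ and $1$ for $|x-x'|\ge2\epsilon(\ell+\ell')$, where $\epsilon$ is small and fixed. If $\psi\ne1$ and $\zeta\ne\zeta'$, both points are in $\mathcal T$. So the part of $I$ with the factor $1-\psi$ is at most $C\int_{\mathcal T}\ell^{-5}$.

In the part with the factor $\psi$ we integrate by parts in $x$ and in $x'$. Inserting $\eta_L\eta_L'$ shows that there is no contribution from infinity. Derivatives of $\psi(\zeta-\zeta')^2$ vanish unless $x$ or $x'$ is in $\mathcal T$, and the terms containing them are at most $C\int_{\mathcal T}v\ell^{-3}$. Since $\Delta|x|^{-3}=9|x|^{-5}$,
$$I\le-9\iint\psi\,(\zeta-\zeta')^2\frac{vv'}{|x-x'|^5}+C\int_{|x|\ge R/2}\ell^{-4}.$$
The last term is $O(R^{-8/5})$.

The annulus $R/4\le|x|\le R/2$ meets $\Gamma$, because otherwise Lemma \ref{lem-far} would contradict $H(t)\ge ct$. By Lemma \ref{lem-flat} there are two disks of radius $R^{9/10}$ in $B_{2R}$ on which $u<b$. One is near this annulus, where $\zeta=0$, and the other is in $\Omega$. Therefore $I\le-cR^{18/5-5}+CR^{-8/5}$. For large $R$ this contradicts (\ref{I-low}). $\Box$

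\begin{lem}\label{lem-turn}
Let $\gamma$ be an arc of $\Gamma$ from $x_1$ to $x_2$, of length at most $R/1000$, where $R=|x_1|$. Then $\tau(x_1)-\tau(x_2)\to0$ as $R\to\infty$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-turn}:}
By Lemma \ref{lem-flat} we may assume that the length is at least $r^*=r^*(x_1)$. Let $d_1$ and $d_2$ be the distances in $\R^3_+$ to $\gamma$ and to $\Gamma\setminus\gamma$. Let $\chi=\zeta((1+d_1)/(1+d_2))$, where now $\zeta=1$ on $[0,\frac14]$ and $\zeta=0$ on $[\frac12,\infty)$. Then $\chi$ is Lipschitz and is supported within distance $R/1000$ of $\gamma$. Multiplying (\ref{ext}) by $\chi\nabla_xU$ gives
\begin{equation}\label{pi-tr}
\int_{\R^3_+}\Big(\frac12|\nabla U|^2\nabla_x\chi-(\nabla U\cdot\nabla\chi)\nabla_xU\Big)+\int_{\R^2}W(u)\nabla_x\chi=0.
\end{equation}
On the support of $\nabla\chi$ the numbers $1+d_1$, $1+d_2$ and $1+d$ are comparable. So both integrands are $O((1+d_1)^{-3})$.

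We first consider the shells $r<|X-x_j|<2r$ with $r\le r^*/10$. Each contributes $O(1)$. For large $r$, Lemma \ref{lem-flat} and Remark \ref{rem-conv} allow us to replace $U$ by $\pm\frac2\pi\arctan(\xi/y)$, where $\xi$ is the signed distance to the tangent line. They also allow us to replace $\chi$ by a $0$-homogeneous function that passes from $0$ to $1$ along this line. The normal component of the integral then vanishes by symmetry, and the tangential component is $\pm\frac2\pi\log2$. Thus the regions $|X-x_j|\le r^*/10$ contribute in total
$$\frac2\pi\log R\,\big(\tau(x_1)-\tau(x_2)+o(1)\big).$$

On the rest of the support $d_1\ge cr^*$, by Lemma \ref{lem-flat}. For dyadic $r\in[cr^*,R/1000]$ we take a maximal $r$-separated set among the points $z\in\gamma$ with $d_2(z)\le20r$, and let $n_r$ be its cardinality. The region $r\le d_1\le2r$ contributes $O(n_r)$, and clearly $n_r\le CR/r$.

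Except for a bounded number of these points $z$, the disk $B_{80r}(z)$ contains neither $x_1$ nor $x_2$. By Lemma \ref{lem-comp} it then contains two disjoint arcs of $\Gamma$ with total length at least $3\cdot80r$. For $r\le cR$, (\ref{length}) now gives $\cS(B_{160r}(z))\ge c/r$. By bounded overlap and Lemma \ref{lem-S},
$$n_r\le C+C\min\Big(\frac Rr,\ \frac rR(\log R)^{3/2}\Big).$$
There are $O(\log\log R)$ values of $r$, so $\sum n_r\le C(\log R)^{3/4}$. The lemma follows from (\ref{pi-tr}). $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{thm-m}:}
We choose a large circle transversal to $\Gamma$. By Lemma \ref{lem-comp}, outside a compact set $\Gamma$ is a finite union of disjoint proper curves $x(s)$, $s\ge0$, parametrized by arc length. By Lemma \ref{lem-turn}, on a distant arc of length $\lambda=|x|/1000$ the quantity $x\cdot\tau$ increases by $(1+o(1))\lambda$. Since $x\cdot\tau\le|x|$, we get $|x(s)|\ge s/2-C$. So the length of these curves in $B_R$ is $O(R)$.

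By Lemma \ref{lem-far}, $\int_{B_R}W(u)\le CR$, and (\ref{up-W}) gives (\ref{growth}). Thus Theorems \ref{thm-q} and \ref{thm-a} apply. Each of the $2N$ directions contains at least one curve, because $u-b$ changes sign across it. At a large good time $s$, two curves in the same direction would be within angle $Ce^{-s/3}$ of each other, by Lemma \ref{lem-cen}(a) and Proposition \ref{prop-one}(iii). Lemma \ref{lem-flat} excludes this. $\Box$

\section{Appendix A: Equilibria of alternating charges}

\begin{lem}\label{lem-poly}
If $\theta_1<\dots<\theta_{2N}<\theta_1+2\pi$ and $f(\theta)=0$, then $\theta_{i+1}-\theta_i=\pi/N$ for all $i$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-poly}:}
We separate the two signs, as in the theory of the poles of KdV potentials \cite{amm}. Let $\Psi(w)=\sum_j(-1)^j\cot\frac{w-\theta_j}2$. The condition $f=0$ says that the Laurent expansion of $\Psi$ at each pole has no constant term. So $\Psi^2-\sum_j\csc^2\frac{w-\theta_j}2$ is entire and periodic. It tends to $0$ at $\pm i\infty$, hence it vanishes. Therefore
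$$\Psi^2+2\Psi'=2\sum_{j\ \rm odd}\csc^2\frac{w-\theta_j}2.$$
For odd $j$ and $z=w-\theta_j$ we have $\Psi=-2/z+a_1z+a_2z^2+\cdots$. So the coefficient of $z$ on the left is $-4a_2+4a_2=0$. Comparing with the right hand side, $(\theta_1,\theta_3,\dots,\theta_{2N-1})$ is a critical point of
$$\sum_{i<j,\ i,j\ \rm odd}\csc^2\frac{\theta_j-\theta_i}2.$$
On the convex set of ordered configurations this function is strictly convex modulo rotations. So the odd points form a regular $N$-gon, and by the same argument so do the even points. Then $0=f_2=N\cot\frac{N(\theta_2-\theta_1)}2$, which gives $\theta_2-\theta_1=\pi/N$. $\Box$

\begin{lem}\label{lem-circ}
At the regular polygon the symmetric matrix $-Df$ has the eigenvalues $m^2$, $-N<m\le N$. Its kernel is spanned by $(1,\dots,1)$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem-circ}:}
The matrix is circulant. Its eigenvalue on the vector $(e^{\pi ijm/N})_j$ is
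$$\frac12\sum_{l=1}^{2N-1}(-1)^{l+1}\frac{1-\cos(\pi lm/N)}{\sin^2(\pi l/2N)}=\sigma(N)-\sigma(N+m),$$
where
$$\sigma(m)=\sum_{l=1}^{2N-1}\frac{\sin^2(\pi lm/2N)}{\sin^2(\pi l/2N)}.$$
Parseval's identity for $1+z+\dots+z^{m-1}$ on the $2N$-th roots of unity gives $\sigma(m)=m(2N-m)$ for $0\le m\le2N$. So the eigenvalue is $m^2$. $\Box$

\section{Appendix B: A residue computation}

Let $V_*$ be a bounded harmonic function on $S$ whose boundary values are locally constant and jump by $2d_j$ at the angles $\theta_j$. Let $Y$ be tangent to $\partial S$ and conformal near these points. Then
\begin{equation}\label{res}
\B_Y(V_*)=\frac2\pi\sum_i\Big(d_i^2\,\partial_\theta Y^\theta(\theta_i)+Y^\theta(\theta_i)\sum_{j\ne i}d_id_j\cot\frac{\theta_i-\theta_j}2\Big).
\end{equation}

To see this, note that $\B_Y$ is conformally invariant. In the coordinate $w=\theta+i\eta$, up to a constant, $V_*=\mathrm{Im}\,\Phi$ with
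$$\Phi'(w)=-\frac1\pi\sum_jd_j\cot\frac{w-\theta_j}2.$$
The tensor $\nabla V_*\otimes\nabla V_*-\frac12|\nabla V_*|^2I$ is divergence free, and its flux against $Y$ through $\partial S$ is zero. Near $\theta_i$ we regard $Y$ as a holomorphic function that is real on the real axis. By the divergence theorem, a small half circle $w=\theta_i+\epsilon e^{i\phi}$ contributes
$$\frac12\,\mathrm{Re}\int_0^\pi Y\,(\Phi')^2\,\epsilon e^{i\phi}d\phi=\frac\pi2\,\mathrm{Res}_{\theta_i}\big(Y(\Phi')^2\big),$$
because the Laurent coefficients are real. With $z=w-\theta_i$ we have
$$(\Phi')^2=\frac{4d_i^2}{\pi^2z^2}+\frac4{\pi^2z}\sum_{j\ne i}d_id_j\cot\frac{\theta_i-\theta_j}2+O(1),$$
and (\ref{res}) follows. The same computation applies on a half plane with one jump $2d$ at the origin and $Y=w$ near the origin. It gives $\B_Y=\frac2\pi d^2$, which is the case used in (\ref{vir}).

\end{document}
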